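\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\f}{\mathbf f}
\newcommand{\x}{\mathbf x}
\newcommand{\s}{\mathbf s}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fT}{\mathfrak T}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fS}{\mathfrak S}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Sing}{Sing}
\renewcommand{\leq}{\leqslant}
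\renewcommand{\geq}{\geqslant}

\begin{document}
\title{Prime points on complete intersections over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count points with irreducible coordinates on complete intersections over $\F_q[t]$, for $q$ large but fixed. Over the integers, the known results on prime points of general forms need a number of variables that is exponential in the degree $d$. Over $\F_q[t]$ we obtain the Hardy--Littlewood formula, with a power saving, for $R$ forms whose Birch rank exceeds $4dR$, and for a Zariski-general form in $n>2d$ variables. The latter range is optimal. This solves Sarnak's saturation problem for these varieties. The proof rests on a version of Katz's bound for singular exponential sums in which the variables are prime, and on a sharp bound for the dimension of the set of frequencies with a large critical locus.
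\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Take a system $\f=(f_1,\ldots,f_R)$ of forms of degree $d\geq2$ in $n$ variables and let
\[
V_\f:\quad f_1(\x)=\cdots=f_R(\x)=0 .
\]
Sarnak's saturation problem (see \cite{BGS}) asks how few prime factors the coordinates can have on a Zariski dense set of integral points of $V_\f$. If $n$ is large and there is no local obstruction, one expects that they can all be prime. An asymptotic formula for the prime points is expected for $n>2dR$, provided that $\f$ is sufficiently non-singular.

What is known over $\mathbb Z$ is far from this. Let $\fB(\f)$ be the Birch rank, that is, the codimension of the locus on which the Jacobian matrix of $\f$ has rank less than $R$. Birch \cite{Bir} counted all integer points when $\fB(\f)>2^{d-1}(d-1)R(R+1)$. In that range Magyar and Titichetrakun \cite{MT} found solutions in which $x_i$ has no prime factor below $|x_i|^{1/u}$, with $u\ll_{d,R}n^{3/2}$. Under a somewhat stronger rank condition, Schindler and Sofos \cite{SS} lowered this to $u\ll_{d,R}\log n/\log\log n$, and they named prime coordinates as the final aim. Prime solutions were first obtained by Cook and Magyar \cite{CM}, with a tower-type condition on the rank. Yamagishi \cite{Yam2} replaced the tower by $4^dd^{O(1)}$ when $R=1$, and Liu and Zhao \cite{LZ} treated non-singular systems with $n\geq4^{d+2}d^2R^5$. Diao and Yamagishi \cite{DY} need $n\geq24d^42^d$ for a non-singular form of degree $d\geq4$.

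This paper is about the same problem over $\F_q[t]$, where the primes are the irreducible polynomials. In that setting Lee \cite{Lee} proved the analogue of Birch's theorem. Pugin \cite{Pug} proposed to view the minor arc sums as complete sums over $\F_q$ and to bound them by a theorem of Katz \cite{Ka1}. For large constant fields this idea has led to asymptotic formulas for sums of about $4d$ powers (Sawin \cite{Sa2}), for sums of more than $2d$ powers (Hase-Liu \cite{HL2}), and for smooth hypersurfaces with $n>2d(d-1)$ (Hase-Liu \cite{HL1}). None of these results imposes a primality condition.

\subsection{Summary of the results}
For every sufficiently large fixed $q$ coprime to $d$, we count prime points under the hypothesis $\fT(\f)>2dR$. Here $\fT(\f)$ is a variant of the Birch rank that takes the coordinate hyperplanes into account; see Theorem~\ref{thm:main}. It is always at least $\fB(\f)/2$, and for a general hypersurface it equals $n$. Thus every smooth hypersurface with $n>4d$ is covered, and a general one is covered in the whole range $n>2d$ in which the formula can hold. From this we deduce the Zariski density of prime points (Theorem~\ref{thm:sat}) and a Waring--Goldbach theorem with $2d+1$ summands (Theorem~\ref{thm:WG}).

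The method has limits. It uses algebraic geometry over $\F_q$ in an essential way, so it proves nothing over $\mathbb Z$, and it does not reach small $q$. For smooth hypersurfaces that are not transverse to the coordinate subspaces, it does not always cover $2d<n\leq4d$.

\subsection{The asymptotic formula}
Let $K=\F_q(t)$ have characteristic $p\nmid d$. From now on the $f_j$ have coefficients in $\F_q[t]$, of degree at most $h$. For a form $F$ we put $\theta_iF=x_i\,\partial_iF$ and
\[
\Sigma(F)=\{\x\in\A^n:\theta_1F(\x)=\cdots=\theta_nF(\x)=0\}.
\]
The \emph{toric rank} of $\f$ is
\[
\fT(\f)=\min\big\{\codim\Sigma(\ba\cdot\f):\ \ba\in\overline K^R\setminus\{\mathbf 0\}\big\}.
\]
When $R=1$ we have $\fT(f)=n$ exactly when the restriction of $f$ to every non-zero coordinate subspace is non-singular. We then call $f$ \emph{transverse}. Transverse forms make up a Zariski open set, which contains the diagonal forms with non-zero coefficients.

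Let $H_m$ be the space of polynomials in $t$ of degree at most $m$. For a place $v$ of $K$, let $\OO_v$ be the completed local ring, $\mathfrak p_v$ its maximal ideal and $q_v=\#(\OO_v/\mathfrak p_v)$. For $w\in H_m$ put $w_v=w$ if $v$ is finite, and $w_\infty=t^{-m}w$. Similarly put $\f_v=\f$ for finite $v$, and $\f_\infty=t^{-h}\f$. In this way elements of $H_m$ can be reduced modulo any effective divisor $W=\sum W_vv$ on $\PP^1$, with values in $\OO_W=\prod_v\OO_v/\mathfrak p_v^{W_v}$. We fix such a divisor $W$, possibly $0$, and a class $\bb\in(\OO_W^\times)^n$.

Let $\mathscr P_e\subset H_e$ be the set of irreducible polynomials of degree $e$, not necessarily monic. For $\s\in H_{de+h}^R$ we wish to estimate
\[
\Pi(e;\s)=\#\{\x\in\mathscr P_e^n:\ \f(\x)=\s,\ \x\equiv\bb\ (\mathrm{mod}\ W)\}.
\]
Let $\mu_v$ be the Haar probability measure on $(\OO_v^\times)^n$, and let $U_v\subset(\OO_v^\times)^n$ be the set of points congruent to $\bb$ modulo $\mathfrak p_v^{W_v}$. The local densities are
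\[
\sigma_v(\s)=\lim_{j\to\infty}q_v^{Rj}\,\mu_v\{\x\in U_v:\ \f_v(\x)\equiv\s_v\ (\mathrm{mod}\ \mathfrak p_v^j)\}.
\]
Our main result is the following.

\begin{theorem}\label{thm:main}
For all $d\geq2$ and $R\geq1$ there is a constant $A=A(d,R)\geq2$ with the following property. Suppose that $p\nmid d$ and
\[
\fT(\f)>2dR,\qquad q\geq A^{n/\fT(\f)} .
\]
Then the limits $\sigma_v(\s)$ exist, and $\fS(\s)=\prod_v\sigma_v(\s)$ converges absolutely and is bounded. As $e\to\infty$ we have, uniformly for $\s\in H_{de+h}^R$,
\[
\Pi(e;\s)=\fS(\s)\Big(\frac{(q-1)q^e}{e}\Big)^{n}q^{-R(de+h+1)}+O\big(q^{(n-Rd-\delta)e}\big),
\]
where $\delta=1/(32d^2R(R+2))$. Moreover, $\fS(\s)>0$ if $\f_v(\x)=\s_v$ has a non-singular solution in $U_v$ for every $v$.
\end{theorem}

In the most familiar cases the condition on $q$ does not involve $n$.

\begin{corollary}\label{cor:main}
Let $p\nmid d$. The hypotheses of Theorem~\ref{thm:main} hold in each of the following cases.
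\begin{enumerate}
\item $\fB(\f)>4dR$ and $q\geq A^{2n/\fB(\f)}$.
\item $\f$ defines a smooth complete intersection in $\PP^{n-1}$, $n\geq(4d+1)R$ and $q\geq A^3$.
\item $R=1$, $f$ is transverse, $n>2d$ and $q\geq A$.
\end{enumerate}
\end{corollary}

The range in (3) cannot be enlarged. The transverse form $\sum_{i\leq d}(x_i^d-x_{d+i}^d)$ has $n=2d$, and it has $\gg q^{de}e^{-d}$ zeros in $\mathscr P_e^n$ with $x_i=x_{d+i}$ for all $i$. The conclusion of Theorem~\ref{thm:main} would allow only $O(q^{de}e^{-2d})$.

\subsection{Applications to the saturation problem}
The natural local condition is that
\begin{equation}\label{eq:local}
\f=\mathbf 0\text{ has a non-singular solution in }(\OO_v^\times)^n\text{ for every place }v\text{ of }K.
\end{equation}

\begin{theorem}\label{thm:sat}
Assume \eqref{eq:local} and the hypotheses of Theorem~\ref{thm:main}. Then the points of $V_\f(\F_q[t])$ all of whose coordinates are irreducible are Zariski dense in $V_\f$.
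\end{theorem}

In the terminology of \cite{SS}, the level of saturation thus takes the smallest possible value, $u=1$.

\subsection{The Waring--Goldbach problem}
The uniformity in $\s$ gives the following.

\begin{theorem}\label{thm:WG}
Let $d\geq2$ and $n\geq2d+1$, and let $q$ be coprime to $d$ and sufficiently large in terms of $d$. Then every $s\in\F_q[t]$ of sufficiently large degree equals $x_1^d+\cdots+x_n^d$ for some irreducible polynomials $x_i$ of degree $\lceil(\deg s)/d\rceil$.
\end{theorem}

\subsection{The method}
Over $\mathbb Z$, primality is removed from the exponential sums by the Cauchy--Schwarz inequality, at a cost in the number of variables. In \S\ref{s:katz} we instead build it into the geometry. We pass to the space of polynomials with ordered roots, and prove Katz's bound with the singular locus replaced by a larger \emph{critical locus}. The use of ordered roots together with vanishing cycles comes from Sawin's work on short intervals \cite{Sa1}. The local analysis at infinity follows Deligne \cite[\S8]{De1}.

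The heart of the paper is \S\ref{s:crit}. There we show that the frequencies whose critical locus has codimension at most $c$ form a variety of dimension at most $dRc/\fT(\f)+O(1)$. Counting frequencies according to such a codimension is an idea of Hase-Liu \cite{HL2}, who used it for the singular loci of diagonal forms. Degenerations also appear in his work \cite{HL1}, where they are applied to a single frequency. Here we let the frequency degenerate inside its family, one Taylor coefficient at a time.

\begin{notation}
We write $k=\overline{\F}_q$, and fix a non-trivial additive character $\psi$ of $\F_q$. In \S\S\ref{s:katz}--\ref{s:minor} we regard $H_m$ as an affine space, whose points are taken over $k$ unless another field is named. Its elements are viewed as binary forms of degree $m$, so that a polynomial of degree less than $m$ has a root at $\infty$. A \emph{linear factor} is a factor in $H_1\setminus\{0\}$. We put
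\[
M=H_e^n,\quad N=\dim M=n(e+1),\quad m=de+h,\quad \rho=\fT(\f),\quad \kappa=dR/\rho .
\]
A \emph{cone} is a non-empty closed subset of a vector space that is stable under scaling. Every component of a cone contains $0$. The theorem on the dimension of fibres therefore gives
\begin{equation}\label{eq:cone}
\dim(C\cap\ker\phi)\geq\dim C-\dim\overline{\phi(C)}
\end{equation}
for every cone $C$ and linear map $\phi$. The letter $B$ denotes a constant that depends only on $d$ and may be enlarged from line to line. Implied constants in estimates may depend on $\f,h,q$ and $W$.
\end{notation}

\section{A version of Katz's theorem with prime variables}\label{s:katz}

For a non-zero $x=c\,\ell_1\cdots\ell_e\in H_e$, with $c\in k^\times$ and linear factors $\ell_j$, define
\[
T(x)=kx+\sum_{j=1}^e\frac{x}{\ell_j}H_1\subset H_e,
\]
and put $T(0)=0$. Clearly $\ell\,T(x)\subset T(\ell x)$ for $\ell\in H_1$. If $g$ is a product of $s$ pairwise non-proportional linear factors of $x\neq0$, then Lagrange interpolation gives
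\begin{equation}\label{eq:T}
T(x)\supset(x/g)H_s,\quad\text{with equality if every root of }x\text{ is a root of }g.
\end{equation}
The \emph{critical locus} of a form $G$ of degree $d$ on $M$ is
\[
\Crit(G)=\{\x\in M:\ \text{the differential of $G$ at $\x$ vanishes on }T(x_1)\times\cdots\times T(x_n)\}.
\]

Let $\cE$ be the variety of pairs $(\x,([\ell_{ij}]))\in M\times(\PP^1)^{ne}$ with $x_i\in k\,\ell_{i1}\cdots\ell_{ie}$ for every $i$. It is a direct sum of $n$ line bundles on $(\PP^1)^{ne}$. Locally we write $x_i=c_i\ell_{i1}\cdots\ell_{ie}$, where $c_1,\ldots,c_n$ are fibre coordinates. The projection $\pi:\cE\to M$ is proper and surjective. Let $M^\circ\subset M$ be the open set on which all $x_i\neq0$. Then $\cE^\circ=\pi^{-1}(M^\circ)$ is finite over $M^\circ$.

The space $T(x_i)$ is spanned by $x_i$ and the spaces $c_i\prod_{j'\neq j}\ell_{ij'}\cdot H_1$. Hence the condition $\x\in\Crit(G)$ is a closed condition on $G$ and a point of $\cE$. Since $\pi$ is proper, the set of pairs $(G,\x)$ with $\x\in\Crit(G)$ is closed. In particular $\Crit(G)$ is a cone.

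For $x\in H_e(\F_{q^r})$ put $\Lambda(x)=\deg P$ if $x\neq0$ and the divisor of $x$ is a multiple of a single closed point $P$ of $\PP^1_{\F_{q^r}}$. Otherwise put $\Lambda(x)=0$. This section is devoted to the next result.

\begin{theorem}\label{thm:katz}
Let $e\geq1$, $d\geq2$ and $p\nmid d$. Let $g$ be a polynomial on $M$, defined over $\F_q$ and of degree at most $d$, and let $G$ be its homogeneous part of degree $d$. Then
\[
\Big|\sum_{\x\in M(\F_q)}\Lambda(x_1)\cdots\Lambda(x_n)\psi(g(\x))\Big|\leq B^{ne}q^{(N+\dim\Crit(G))/2}.
\]
\end{theorem}

We use $l$-adic cohomology with $l\neq p$, and write $\cL_\psi$ for the Artin--Schreier sheaf. Call a complex \emph{semiperverse} if its cohomology sheaf in degree $-j$ has support of dimension at most $j$, for every $j$. We need the following standard facts.
\begin{enumerate}
\item[(a)] The Fourier transform preserves semiperversity \cite[Th.~1.3.2.3]{Lau}, and so does the nearby cycles functor \cite[4.4.2]{BBD}.
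\item[(b)] For a family over a curve $S$, vanishing cycles commute with proper direct image and smooth pullback \cite[Exp.~XIII]{SGA7}. They are zero for a sheaf on $X\times S$ that is pulled back from $X$ \cite[Th.~finitude, 2.16]{SGA4}.
\end{enumerate}

\begin{lemma}\label{lem:vanish}
With $\gamma=\dim\Crit(G)$, we have $H^i_c(\cE^\circ,\cL_\psi(g\circ\pi))=0$ for $i>N+\gamma$.
\end{lemma}

\begin{proof}
Let $\mathcal F$ be the extension by zero to $M$ of the sheaf $\pi_*\overline{\mathbb Q}_l$ on $M^\circ$. The groups in question are $H^i_c(M,\mathcal F\otimes\cL_\psi(g))$. The complex $\mathcal F\otimes\cL_\psi(g)[N]$ is semiperverse. By (a), for all linear forms $\xi$ in a dense open set,
\begin{equation}\label{eq:generic}
H^i_c(M,\mathcal F\otimes\cL_\psi(g+\xi))=0\qquad(i>N).
\end{equation}
Fix such a $\xi$ and consider the family $g+\tau\xi$ over the $\tau$-line $S$. Its generic member also satisfies \eqref{eq:generic}.

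Let $\overline M=\PP(M\oplus k)$ and $\overline\cE=\PP(\cE\oplus\OO)$ be the projective completions. The variety $\overline\cE$ is smooth and projective, with homogeneous fibre coordinates $(c_1:\cdots:c_n:z)$, and $\pi$ extends to a morphism $\overline\cE\to\overline M$. The complement of $\cE^\circ$ is the normal crossings divisor $zc_1\cdots c_n=0$. Let $\cG'$ be the extension by zero of $\cL_\psi((g+\tau\xi)\circ\pi)$ from $\cE^\circ\times S$ to $\overline\cE\times S$. Its derived direct image on $\overline M\times S$ is the extension by zero $\cG$ of $\mathcal F\otimes\cL_\psi(g+\tau\xi)$.

We claim that the vanishing cycles of $\cG'$ at $\tau=0$ are zero at every point $y\in\overline\cE$ that does not lie above the subset $\PP(\Crit(G))$ of the hyperplane at infinity. If $z(y)\neq0$, then near $y$ the sheaf $\cG'$ is the tensor product of a lisse sheaf and a pullback from $\cE$, so (b) applies.

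Now let $z(y)=0$, and let $J=\{i:c_i(y)=0\}$. Work in a chart $c_{i_0}=1$ around $y$, and let $\x\in M$ be the image under $\pi$ of the point of $\cE$ with the same coordinates $c_i,\ell_{ij}$ as $y$. In this chart
\[
(g+\tau\xi)\circ\pi=\Phi/z^d,
\]
where $\Phi$ is regular. As $d\geq2$, the restriction of $\Phi$ to $z=0$ is $G\circ\pi$, independently of $\tau$. There are two cases.

If $G(\x)\neq0$, then \'etale locally we may put $z'=z\Phi^{-1/d}$, because $p\nmid d$. The map $(z',(c_i)_{i\in J},\tau)$ is smooth at $(y,0)$, and $\cG'$ is the pullback of the extension by zero of $\cL_\psi(z'^{-d})$ from $z'\prod_Jc_i\neq0$.

If $G(\x)=0$, we use that $\x\notin\Crit(G)$. The differential of $\pi$ on the subbundle $\{c_i=0:i\in J\}$ has image $T(x_1)\times\cdots\times T(x_n)$ at our point. So $G\circ\pi$ has non-zero differential along this subbundle. Since $G\circ\pi$ is homogeneous and vanishes at the point, the same is true in the chart $c_{i_0}=1$. Thus $(z,(c_i)_{i\in J},\Phi,\tau)$ is smooth at $(y,0)$, and $\cG'$ is the pullback of the extension by zero of $\cL_\psi(\Phi/z^d)$ from $z\prod_Jc_i\neq0$.

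In both cases the sheaf on the target does not depend on $\tau$, and the claim follows from (b).

By (b) again, the complex $R\Phi\cG$ of vanishing cycles is supported on $\PP(\Crit(G))$, which has dimension $\gamma-1$. By (a) and the triangle $\cG_0\to R\Psi\cG\to R\Phi\cG$, the complex $R\Phi\cG[N]$ is semiperverse. A semiperverse complex supported in dimension $\gamma-1$ has no cohomology above degree $\gamma-1$. Indeed, its sheaf in degree $-j$ contributes only to degrees at most $2\min(j,\gamma-1)-j$. Now consider the exact sequence
\[
H^{i-1}(\overline M,R\Phi\cG)\to H^i(\overline M,\cG_0)\to H^i(\overline M,R\Psi\cG).
\]
The first term is zero for $i>N+\gamma$. The last term is the cohomology of the geometric generic fibre, which is zero for $i>N$. The middle term is the group we want.
\end{proof}

The map $\pi$ has degree $(e!)^n$, so the Betti numbers of $\cE^\circ$ are too large for Lemma~\ref{lem:vanish} to be used directly. We get round this by writing the sum in a second way. Let $\psi_r=\psi\circ\mathrm{Tr}_{\F_{q^r}/\F_q}$ and
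\[
S_r=\sum_{\x\in M(\F_{q^r})}\Lambda(x_1)\cdots\Lambda(x_n)\psi_r(g(\x)).
\]

\begin{lemma}\label{lem:betti}
There are distinct non-zero complex numbers $\omega$ and integers $m_\omega$, with $\sum|m_\omega|\leq B^{ne}$, such that $S_r=\sum m_\omega\omega^r$ for all $r\geq1$.
\end{lemma}

\begin{proof}
We work over $\F_{q^r}$. If $x$ is a non-zero constant then $\Lambda(x)=1$, and if $0<\deg x<e$ then $\Lambda(x)=0$. If $\deg x=e$, then $\Lambda(x)=\sum\mu(y)\deg z$, summed over the factorisations $x=yz$ with $y$ monic. For a monic $y$ of degree $a\geq1$, let $w_{a-1}$ be the coefficient of $t^{a-1}$ in $w$. The evaluation of Ramanujan's sum gives
\[
\mu(y)=\sum_{\substack{w\in H_{a-1}\\ \gcd(w,y)=1}}\psi_r(w_{a-1})=\sum_{\substack{w,w',w''\in H_{a-1}\\ ww'+yw''=1}}\psi_r(w_{a-1}).
\]
The first equality follows by detecting the coprimality with $\mu$. The second holds because $w'$ and $w''$ exist precisely when $\gcd(w,y)=1$, and are then unique. A condition that a coefficient $\lambda$ be non-zero can be written as $\lambda\lambda'=1$ with one more variable.

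So $S_r$ is a linear combination of at most $(e+1)^n$ sums, with integer coefficients at most $e^n$ that do not depend on $r$. Each sum runs over the $\F_{q^r}$-points of a set given by $O(ne)$ equations of degree at most $2$ in $O(ne)$ variables, and has a phase of degree at most $2d$. Here the implied constants are absolute. Detecting the equations with additive characters turns it into a fixed power of $q^{-r}$ times a complete sum in $O(ne)$ variables, with a phase of degree at most $2d$. By Bombieri's theorem \cite{Bom} (see also \cite{Ka2}), the complete sums of a polynomial of degree at most $2d$ in $\nu$ variables have the form $\sum\pm\omega^r$ with at most $B^\nu$ terms. Collecting equal values of $\omega$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:katz}]
Fix $r$, and let $X$ be the Weil restriction of $\PP^1$ from $\F_{q^{re}}$ to $\F_{q^r}$. The norm map from $X$ to the space $\PP(H_e)$ of divisors is a twisted form of $(\PP^1)^e\to\PP(H_e)$. The number of rational points above the divisor of $x$ is $\Lambda(x)$. Hence $S_r$ is the sum of $\psi_r\circ g$ over the rational points of $M^\circ\times_{\PP(H_e)^n}X^n$, which over $k$ is isomorphic to $\cE^\circ$ as a scheme over $M^\circ$.

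By the trace formula and Deligne's theorem \cite{De2}, Frobenius contributes at most $q^{ri/2}\dim H^i_c$ in degree $i$. Lemma~\ref{lem:vanish} therefore gives $|S_r|\leq b\,q^{r(N+\gamma)/2}$, where $b$ is a sum of Betti numbers and is independent of $r$. By considering the poles of $\sum_rS_rZ^r$, we see that $|\omega|\leq q^{(N+\gamma)/2}$ whenever $m_\omega\neq0$ in Lemma~\ref{lem:betti}. Taking $r=1$ completes the proof.
\end{proof}

\section{Critical loci in families}\label{s:crit}

In this section we assume only that $\rho\geq1$. Let $V_e$ be the dual space of $H_m^R$, where $m=de+h$. Its elements are the frequencies of the circle method. For $\alpha\in V_e$ we write $\Crit(\alpha)=\Crit(\alpha\circ\f)$. Thus
\[
\x\in\Crit(\alpha)\iff\alpha(y\,\partial_i\f(\x))=0\quad\text{for all }i\text{ and all }y\in T(x_i).
\]
Put
\[
c(\alpha)=N-\dim\Crit(\alpha),\qquad Z_c(e)=\{\alpha\in V_e:\ c(\alpha)\leq c\}.
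\]
The set of pairs $(\alpha,\x)$ with $\x\in\Crit(\alpha)$ is closed, and its fibres over $V_e$ are cones. So $Z_c(e)$ is closed. All of this is compatible with replacing $k$ by a larger algebraically closed field.

\begin{proposition}\label{prop:dim}
For all $e,c\geq0$ we have $\dim Z_c(e)\leq\kappa c+C_0$, where $C_0=dR(d+h)$.
\end{proposition}

We begin with a normalisation. The set of $(t_0,[\ba])\in\A^1\times\PP^{R-1}$ with $\codim\Sigma(\ba\cdot\f|_{t=t_0})<\rho$ is closed. Its image in $\A^1$ is closed and misses the generic point, so it is finite. After translating $t$ by an element of $k$, we may thus assume that
\begin{equation}\label{eq:good}
\dim\Sigma(\ba\cdot\f|_{t=0})\leq n-\rho\qquad\text{for all }\ba\neq\mathbf 0,
\end{equation}
where $\ba$ may have entries in any extension of $k$.

Write $\alpha=(\alpha_0,\ldots,\alpha_m)$ with $\alpha_j\in k^R$, where $\alpha(\sum\mathbf w_jt^j)=\sum\alpha_j\cdot\mathbf w_j$. Fix an irreducible component $Z$ of $Z_c(e)$. Let $Y_j$ be the closure of the image of $Z$ under $\alpha\mapsto(\alpha_j,\ldots,\alpha_m)$, and let $Y_{m+1}$ be a point. Call $j\in[0,m]$ a \emph{jump} if $\dim Y_j>\dim Y_{j+1}$. Then
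\begin{equation}\label{eq:jumps}
\dim Z\leq R\cdot\#\{\text{jumps}\}.
\end{equation}

For an algebraically closed field $\Omega\supset k$, let $\Omega'$ be an algebraic closure of $\Omega(\!(\varpi)\!)$. It is a valued field with residue field $\Omega$. A vector or polynomial over $\Omega'$ is \emph{integral} if all its coefficients lie in the valuation ring.

\begin{lemma}\label{lem:val}
\begin{enumerate}
\item If $C'$ is a cone over $\Omega'$, then the reductions of its integral points form a cone over $\Omega$ of the same dimension.
\item If $j$ is a jump and $\alpha\in Z(\Omega)$, then there is $\alpha'\in Z(\Omega')$ such that $\alpha'_j$ is not integral, while $\alpha'_{j'}$ is integral and reduces to $\alpha_{j'}$ for every $j'>j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The cone $C'$ is defined over a finite extension of $\Omega(\!(\varpi)\!)$. Its closure over the valuation ring of that extension is graded and flat. So the special fibre is a cone with the same Hilbert function. By flatness, each point of the special fibre lifts to an integral point over a further finite extension.

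(2) Let $\overline Y$ be the closure of $Y_j\subset\A^R\times Y_{j+1}$ in $\PP^R\times Y_{j+1}$. The map $\overline Y\to Y_{j+1}$ is proper and surjective, and all its fibres have positive dimension. So the fibre above $(\alpha_{j+1},\ldots,\alpha_m)$ contains a point $y$ at infinity. The image of $Z$ contains a dense open subset $U$ of $\overline Y$. A curve through $y$ that meets $U$ gives an $\Omega(\!(\varpi)\!)$-point of $U$ which specialises to $y$. Lift it to a point $\alpha'\in Z(\Omega')$.
\end{proof}

The next lemma says that every jump in a given residue class modulo $d$ contributes $\rho$ to the codimension of the critical locus.

\begin{lemma}\label{lem:jump}
Let $0\leq r\leq\min(d-1,e)$. Then the number of $j\in[0,e-r]$ for which $dj+r$ is a jump is at most $c/\rho$.
\end{lemma}

\begin{proof}
Fix a monic $u\in k[t]$ of degree $r$ with distinct non-zero roots. For $0\leq j\leq e-r+1$ let
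\[
M^{(j)}=(t^ju\,H_{e-r-j})^n\subset M ,
\]
so that $M^{(e-r+1)}=0$. For $\alpha\in V_e(\Omega)$, let $\Gamma_j(\alpha)$ be the set of $\x\in M^{(j)}(\Omega)$ with the following property:
\begin{equation}\label{eq:star}
\alpha\Big(\theta_i\f(\x)\,\frac{t^{r+s}}{ug}\Big)=0
\end{equation}
whenever $x_i\neq0$ and $g$ is a product of $s\geq0$ pairwise non-proportional linear factors of $x_i$, none of which vanishes at a root of $tu$.

The argument of $\alpha$ in \eqref{eq:star} is $y\,\partial_i\f(\x)$ with $y=t^{r+s}x_i/(ug)$. It lies in $H_m^R$ and is divisible by $t^{dj+r}$. Also $y\in T(x_i)$, by \eqref{eq:T}. Consequently
\begin{equation}\label{eq:incl}
\Crit(\alpha)\cap M^{(0)}\subset\Gamma_0(\alpha),\qquad\Gamma_j(\alpha)\cap M^{(j+1)}=\Gamma_{j+1}(\alpha).
\end{equation}

Let $J_j$ be the number of $j'\in[0,j)$ for which $dj'+r$ is a jump. We prove the following by induction on $j$.
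\begin{quote}
For every algebraically closed $\Omega\supset k$ and every $\alpha\in Z(\Omega)$, the set $\Gamma_j(\alpha)$ contains a cone of dimension at least $n(e+1-r-j)-c+\rho J_j$.
\end{quote}
For $j=e-r+1$ this says that $\rho J_{e-r+1}\leq c$, which is the lemma. The case $j=0$ follows from \eqref{eq:incl} and \eqref{eq:cone}. So does the step from $j$ to $j+1$ when $dj+r$ is not a jump.

Suppose then that $j_0=dj+r$ is a jump, and let $\alpha\in Z(\Omega)$. Take $\alpha'\in Z(\Omega')$ as in Lemma~\ref{lem:val}(2) for the jump $j_0$. Write $\alpha'_{j_0}=\lambda\ba'$, where $|\lambda|>1$ and $\ba'$ is integral with reduction $\ba\neq\mathbf 0$. The induction hypothesis over $\Omega'$ gives a cone $C'\subset\Gamma_j(\alpha')$. Let $C\subset M^{(j)}(\Omega)$ be its reduction, which has the same dimension. It is enough to prove that
\begin{enumerate}
\item[(i)] the linear map $\x\mapsto(t^{-j}\x)|_{t=0}$ sends $C$ into $\Sigma(\ba\cdot\f|_{t=0})$;
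\item[(ii)] $C\cap M^{(j+1)}\subset\Gamma_{j+1}(\alpha)$.
\end{enumerate}
Indeed, the map in (i) has kernel $M^{(j+1)}$ on $M^{(j)}$. So (i), \eqref{eq:good} and \eqref{eq:cone} give $\dim(C\cap M^{(j+1)})\geq\dim C'-n+\rho$.

Let $\x\in C$, and let $\mathbf X\in C'$ be an integral lift of $\x$.

To prove (i), note that $\alpha'(\theta_i\f(\mathbf X)t^r/u)=0$ for every $i$. This is \eqref{eq:star} with $s=0$, and it is trivial if $X_i=0$. The polynomial $\theta_i\f(\mathbf X)t^r/u$ is integral and divisible by $t^{j_0}$. Its coefficient of $t^{j_0}$ is the value of $\theta_i\f(t^{-j}\mathbf X)/u$ at $t=0$. Divide the equation by $\lambda$ and reduce. Only the term containing $\alpha'_{j_0}$ survives, and we find that $\ba\cdot\theta_i\f(t^{-j}\x)$ vanishes at $t=0$. This is (i).

To prove (ii), assume that $\x\in M^{(j+1)}$, and let $i$ and $g$ be as in \eqref{eq:star}. Since $x_i\neq0$, the form $X_i$ is a product of integral linear factors with non-zero reductions, and these reductions give the factorisation of $x_i$. Hence $g$ lifts to a product $\widetilde g$ of $s$ pairwise non-proportional linear factors of $X_i$, none of which vanishes at a root of $tu$. The reduction of $X_i/t^j$ vanishes at $t=0$, so $X_i/t^j$ has a factor $t-z$ with $|z|<1$. Put
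\[
\Theta=\theta_i\f(\mathbf X)\,\frac{t^{r+s+1}}{u\,\widetilde g\,(t-z)}=t^{j+r+s+1}\,\partial_i\f(\mathbf X)\,\frac{X_i}{t^ju\,\widetilde g\,(t-z)}.
\]
We have $\alpha'(\Theta)=0$. If $z\neq0$, this is \eqref{eq:star} for $\mathbf X$ and the product $\widetilde g\,(t-z)$. If $z=0$, it is \eqref{eq:star} for $\mathbf X$ and $\widetilde g$. The last fraction in the display is an integral polynomial, and $t^{(d-1)j}$ divides $\partial_i\f(\mathbf X)$. So $\Theta$ is integral and divisible by $t^{j_0+1}$. The equation $\alpha'(\Theta)=0$ therefore involves only the $\alpha'_{j'}$ with $j'>j_0$, and we may reduce it. As $\Theta$ reduces to $\theta_i\f(\x)t^{r+s}/(ug)$, we obtain \eqref{eq:star} for $\x$ and $\alpha$. This is (ii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dim}]
If $e<d-1$ then $\dim V_e\leq C_0$. Otherwise Lemma~\ref{lem:jump} applies to every residue class $r$ modulo $d$. In each class, at most $d+h$ integers of $[0,m]$ exceed $d(e-r)+r$. So there are at most $d(c/\rho+d+h)$ jumps, and \eqref{eq:jumps} gives the result.
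\end{proof}

For $g\in H_s$, let $\alpha g$ be the linear form $\mathbf w\mapsto\alpha(g\mathbf w)$ on $H_{m-s}^R$. We next show that a frequency with a large critical locus has a small denominator.

\begin{corollary}\label{cor:weyl}
Let $0\leq Q\leq e$ and $\alpha\in V_e(\F_q)$. If $d(\kappa c(\alpha)+C_0)\leq Q$, then $\alpha g=0$ for some non-zero $g\in H_Q(\F_q)$.
\end{corollary}

\begin{proof}
Let $\ell\in H_1$ be non-zero. If $\ell\x\in\Crit(\alpha)$, then $\x\in\Crit(\alpha\ell^d)$, because $\ell\,T(x_i)\subset T(\ell x_i)$. The subspace $\ell H_{e-1}^n$ has codimension $n$ in $M$, so \eqref{eq:cone} gives $c(\alpha\ell^d)\leq c(\alpha)$.

Put $c=c(\alpha)$ and $r=\lfloor\kappa c+C_0\rfloor$, so that $1\leq r\leq e$. By iteration, $u\mapsto\alpha u^d$ maps $H_r$ to $Z_c(e-r)$. The source has dimension $r+1$, and by Proposition~\ref{prop:dim} the target has dimension at most $r$. The fibre above $0$ contains $0$, so it has positive dimension. Thus $\alpha u^d=0$ for some $u\neq0$. Since $dr\leq Q$, the linear equation $\alpha g=0$ has a non-zero solution in $H_Q$ over $k$, and hence also over $\F_q$.
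\end{proof}

\section{The minor arcs}\label{s:minor}

From now on we assume that $\rho>2dR$, so that $\kappa<1/2$ and $R\leq n$, and that $e\geq2$. For $\alpha\in V_e(\F_q)$ put
\[
S(\alpha)=\sum_{\substack{\x\in\mathscr P_e^n\\ \x\equiv\bb\ (\mathrm{mod}\ W)}}\psi(\alpha(\f(\x))).
\]

\begin{lemma}\label{lem:point}
We have $S(\alpha)\ll B^{ne}q^{ne-c(\alpha)/2}$.
\end{lemma}

\begin{proof}
We detect the congruence with additive characters. This adds a linear form to the phase, and does not change its part of degree $d$. Next write $e\mathbf 1_{\mathscr P_e}=\Lambda-\Lambda'$. The function $\Lambda'\geq0$ is supported on proper powers, and $\sum_x\Lambda'(x)\ll q^{e/2}$.

Expand the product over $i$, and consider the term in which $\Lambda$ is chosen exactly for $i\in I$. Fix the $x_i$ with $i\notin I$. The part of degree $d$ of the phase is then the restriction of $\alpha\circ\f$ to the subspace $\{x_i=0:i\notin I\}$. Since $T(0)=0$, its critical locus is the intersection of $\Crit(\alpha)$ with this subspace. By Theorem~\ref{thm:katz}, or trivially if $I$ is empty, the term is
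\[
\ll q^{(n-|I|)e/2}\,B^{ne}q^{(|I|(e+1)+\dim\Crit(\alpha))/2}\ll B^{ne}q^{ne-c(\alpha)/2}.\qedhere
\]
\end{proof}

To count the rational points of $Z_c(e)$ we need a bound for a degree. The degree of an affine algebraic set means the sum of the degrees of its irreducible components. We use three facts (see \cite{Hei}). A subset of $\A^\nu$ defined by equations of degree at most $D$ has degree at most $D^\nu$. Taking the closure of a linear projection does not increase the degree. Finally, $\#(Y\cap\F_q^\nu)\leq q^{\dim Y}\deg Y$ for every closed $Y\subset\A^\nu_k$.

\begin{lemma}\label{lem:count}
For $0\leq c\leq N$, the number of $\alpha\in V_e(\F_q)$ with $c(\alpha)\leq c$ is $O(B^{ne}q^{\kappa c})$.
\end{lemma}

\begin{proof}
If $c=N$, then $Z_c(e)=V_e$ is a linear space and Proposition~\ref{prop:dim} suffices. Let $c<N$. For a subspace $L\subset M$ of dimension $c+1$, put
\[
Z_L=\{\alpha\in V_e:\ \Crit(\alpha)\cap L\neq\{0\}\}.
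\]
This set is closed, and it contains $Z_c(e)$. We show that $\dim Z_L\leq\kappa c+C_0$ for general $L$, and that $\deg Z_L\ll B^{ne}$ for every $L$. The lemma then follows.

Let $c'>c$, and consider the triples $(\alpha,[\x],L)$ with $c(\alpha)=c'$ and $0\neq\x\in\Crit(\alpha)\cap L$. Passing through a given point of $\PP(M)$ imposes $N-c-1$ conditions on $L$. By Proposition~\ref{prop:dim}, the triples with a given general $L$ therefore form a set of dimension at most
\[
(\kappa c'+C_0)+(N-c'-1)-(N-c-1)\leq\kappa c+C_0 .
\]
This gives the bound for the dimension.

For the degree, we describe $\Crit(\alpha)$ by few equations of small degree. By \eqref{eq:T} and the definition of $T$, we have $\x\in\Crit(\alpha)$ if and only if the following holds for each $i$. Either $x_i=0$, or $x_i=bw$ with $w\in H_s$ and $b\in H_{e-s}$ for some $s$, where every root of $b$ is a root of $w$ and $\alpha(\partial_i\f(\x)\,bH_s)=0$.

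For non-zero $b$ and $w$, every root of $b$ is a root of $w$ if and only if there is a chain of forms
\[
b_0=b,\quad w_0=w,\qquad b_j=y_jb_{j+1}^2,\qquad w_j=y_jy_j'=w_{j+1}w_j'\qquad(0\leq j<J),
\]
with $b_J\in H_0$, and with all forms of index $j$ of degree at most $e/2^j$. Indeed, given such a chain, each root of $b$ is a root of some $y_j$, hence of $w_j$, hence of $w$. Conversely, one may take $y_j$ to be the product of the distinct linear factors of odd multiplicity in $b_j$, and $w_{j+1}$ to be the product of the distinct linear factors of $b_{j+1}$. Then $J\leq\log_2e+1$. Such a chain has $O(e)$ coefficients in all, and there are at most $B^e$ possibilities for the degrees in it.

It follows that $\{(\alpha,\x):\x\in\Crit(\alpha)\cap L\}$ is a union of at most $B^{ne}$ projections of algebraic sets, each defined by equations of degree at most $d+1$ in at most $Bne+\dim V_e$ variables. Discard the components on which $\x$ is identically zero, and project the others to $V_e$. The closures of the images have union $Z_L$. Hence $\deg Z_L\ll B^{ne}$.
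\end{proof}

For $0\leq Q\leq e$ define the major arcs by
\[
\fM(Q)=\{\alpha\in V_e(\F_q):\ \alpha g=0\text{ for some non-zero }g\in H_Q(\F_q)\}.
\]

\begin{proposition}\label{prop:minor}
Let $\lambda=(\rho-2dR)/(2d^2R)$. Then for $0\leq Q\leq e$ we have
\[
\sum_{\alpha\notin\fM(Q)}|S(\alpha)|\ll B^{ne}q^{ne-\lambda Q}.
\]
\end{proposition}

\begin{proof}
By Corollary~\ref{cor:weyl}, every $\alpha$ in the sum has $c(\alpha)>(Q/d-C_0)/\kappa$. Lemmas~\ref{lem:point} and~\ref{lem:count} bound the sum by
\[
\ll B^{ne}q^{ne}\sum_{c>(Q/d-C_0)/\kappa}q^{-(1/2-\kappa)c}.
\]
The series is geometric, and $(1/2-\kappa)/(d\kappa)=\lambda$.
\end{proof}

\section{Local densities and the proof of Theorem~\ref{thm:main}}\label{s:major}

In this section all polynomials have coefficients in $\F_q$.

\subsection{The choice of parameters}
Since $\rho\geq2dR+1$, we have
\[
\lambda\geq\frac1{2d^2R}\qquad\text{and}\qquad\lambda\geq\frac{\rho}{2d^2R(2dR+1)}.
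\]
Let $B$ be the constant of Proposition~\ref{prop:minor}. By the second inequality we can choose $A=A(d,R)$ so that $q\geq A^{n/\rho}$ implies $B^n\leq q^{\lambda/(8R+16)}$. By the first, $\lambda/(8R+16)\geq2\delta$. Put
\[
Q_e=\lfloor e/(4R+8)\rfloor .
\]
For large $e$, Proposition~\ref{prop:minor} gives
\begin{equation}\label{eq:minor}
\sum_{\alpha\notin\fM(Q)}|S(\alpha)|\ll q^{(n-2\delta)e}\qquad\text{for }Q\in\{Q_e-1,Q_e\}.
\end{equation}

\subsection{The major arcs}
Let $\chi$ be a continuous additive character of $\prod_v\OO_v^R$. Its \emph{conductor} is the least effective divisor $D$ such that $\chi$ factors through $\OO_D^R$, and we write $\deg\chi=\deg D$. Through the map $\mathbf w\mapsto(\mathbf w_v)_v$, the character $\chi$ restricts to a character of $H_m^R$. This restriction equals $\psi\circ\alpha_\chi$ for a unique $\alpha_\chi\in V_e(\F_q)$.

If $D$ is the divisor of a non-zero $g\in H_s$ and $s\leq m$, then $H_m\to\OO_D$ is surjective with kernel $gH_{m-s}$. It follows that, for $Q\leq Q_e$, the map $\chi\mapsto\alpha_\chi$ is a bijection from $\{\chi:\deg\chi\leq Q\}$ to $\fM(Q)$. For injectivity, note that the quotient of two such characters has conductor of degree at most $2Q\leq m$.

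Writing $\chi=\prod_v\chi_v$, we put
\[
\mathcal A(\chi)=\prod_v\int_{U_v}\chi_v(\f_v(\x))\,d\mu_v(\x),\qquad P=\frac{(q-1)q^e}{e}.
\]
Almost all factors of $\mathcal A(\chi)$ are $1$, and $\mathcal A(\chi)$ does not depend on $e$.

\begin{lemma}\label{lem:major}
For large $e$ we have
\[
\sum_{\deg\chi\leq Q_e}\big|P^{-n}S(\alpha_\chi)-\mathcal A(\chi)\big|\ll e^2q^{-e/4}.
\]
\end{lemma}

\begin{proof}
We use the prime polynomial theorem in progressions with prescribed leading coefficients, which is a consequence of Weil's Riemann hypothesis (see \cite{Hay,Rhi}). For an effective divisor $D$ on $\PP^1$ with $\deg D<e$, and for $y\in\OO_D^\times$, it states that
\[
\#\{x\in\mathscr P_e:\ x\equiv y\ (\mathrm{mod}\ D)\}=\frac{P}{\#\OO_D^\times}+O\big((\deg D+1)q^{e/2}\big).
\]
Take $D$ to be the sum of $W$ and the conductor of $\chi$. Every $x\in\mathscr P_e$ is then a unit modulo $D$, and the relative error in the formula is $O(e^2q^{Q_e-e/2})$. Splitting $S(\alpha_\chi)$ into residue classes modulo $D$ gives
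\[
P^{-n}S(\alpha_\chi)=\mathcal A(\chi)+O(e^2q^{Q_e-e/2}).
\]
There are $O(q^{(R+1)Q_e})$ characters $\chi$ with $\deg\chi\leq Q_e$, and $(R+2)Q_e\leq e/4$.
\end{proof}

\subsection{The singular series}
As in Birch's work, the minor arc estimate also controls the singular series.

\begin{lemma}\label{lem:series}
We have $\sum_{\deg\chi=j}|\mathcal A(\chi)|\ll q^{-(4R+8)\delta j}$.
\end{lemma}

\begin{proof}
We may assume that $j$ is large. Take $e=(4R+8)j$, so that $Q_e=j$. The characters of degree exactly $j$ give distinct frequencies outside $\fM(j-1)$. By \eqref{eq:minor} and Lemma~\ref{lem:major}, the sum is
\[
\ll e^nq^{-2\delta e}+e^2q^{-e/4}\ll q^{-\delta e}.\qedhere
\]
\end{proof}

So the series $\sum_\chi\mathcal A(\chi)\chi(-\s)$ converges absolutely and is bounded uniformly in $\s$. Its terms are products over $v$, so it is an absolutely convergent Euler product. By orthogonality, the part of the factor at $v$ that comes from characters trivial on $(\mathfrak p_v^j)^R$ equals
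\[
q_v^{Rj}\,\mu_v\{\x\in U_v:\ \f_v(\x)\equiv\s_v\ (\mathrm{mod}\ \mathfrak p_v^j)\}.
\]
Therefore $\sigma_v(\s)$ exists and the series equals $\fS(\s)$. By Hensel's lemma, a non-singular solution in $U_v$ makes $\sigma_v(\s)$ positive. If there is one for every $v$, absolute convergence gives $\fS(\s)>0$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By orthogonality,
\[
\Pi(e;\s)=q^{-R(m+1)}\sum_{\alpha\in V_e(\F_q)}S(\alpha)\psi(-\alpha(\s)).
\]
We apply \eqref{eq:minor} outside $\fM(Q_e)$ and Lemma~\ref{lem:major} on $\fM(Q_e)$. This gives
\[
\Pi(e;\s)=q^{-R(m+1)}P^n\Big(\sum_{\deg\chi\leq Q_e}\mathcal A(\chi)\chi(-\s)+O(q^{-\delta e})\Big).
\]
By Lemma~\ref{lem:series}, the sum is $\fS(\s)+O(q^{-\delta e})$.
\end{proof}

\section{Proof of Corollary~\ref{cor:main} and Theorems~\ref{thm:sat} and~\ref{thm:WG}}

For a form $F$, let $\Sing F\subset\A^n$ be the common zero set of the $\partial_iF$. The next inequality is a close relative of one used by Yamagishi \cite{Yam1,Yam2}.

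\begin{lemma}\label{lem:rank}
For every form $F$ of degree $d\geq2$ we have $2\codim\Sigma(F)\geq\codim\Sing F$.
\end{lemma}

\begin{proof}
The set $\Sigma(F)$ is the union, over $I\subset\{1,\ldots,n\}$, of the cones
\[
\Sigma_I=\{\x:\ x_i=0\text{ for }i\in I,\ \partial_iF(\x)=0\text{ for }i\notin I\}.
\]
Clearly $\codim\Sigma_I\geq|I|$. Imposing the $|I|$ homogeneous equations $\partial_iF=0$, for $i\in I$, gives a subset of $\Sing F$. So we also have $\codim\Sigma_I\geq\codim\Sing F-|I|$. Add the two inequalities.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The locus on which the Jacobian matrix of $\f$ has rank less than $R$ is the union of the sets $\Sing(\ba\cdot\f)$ with $\ba\neq\mathbf 0$. So Lemma~\ref{lem:rank} gives $\fT(\f)\geq\fB(\f)/2$, which proves (1).

In case (2), the form $\ba\cdot\f$ vanishes on $\Sing(\ba\cdot\f)$ by Euler's identity. Hence $R-1$ further homogeneous equations cut out the intersection of this cone with $V_\f$, and by smoothness the intersection is $\{\mathbf 0\}$. Thus $\dim\Sing(\ba\cdot\f)\leq R-1$, and $\fT(\f)\geq(n-R+1)/2$. This exceeds $2dR$ and is at least $n/3$.

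In case (3) we have $\fT(f)=n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sat}]
Since $\Sing(\ba\cdot\f)\subset\Sigma(\ba\cdot\f)$, the Jacobian matrix has full rank outside a set of dimension at most $n-\rho+R-1\leq n-R-2$. So $V_\f$ is a complete intersection that is smooth in codimension one, and hence it is geometrically normal. Being a cone, it is geometrically connected, and therefore geometrically irreducible.

Fix a finite place $v$, and let $X\subset(\OO_v^\times)^n$ be the set of non-singular zeros of $\f$. By \eqref{eq:local}, it is a non-empty open subset of the smooth $K_v$-points of $V_\f$, so it is Zariski dense. Given $\mathbf y\in X$ and $j\geq1$, apply Theorem~\ref{thm:main} with $\s=\mathbf 0$, $W=jv$ and $\bb$ the class of $\mathbf y$. Then $\fS(\mathbf 0)$ is positive and independent of $e$. So there is a zero with irreducible coordinates that is congruent to $\mathbf y$ modulo $\mathfrak p_v^j$. The $v$-adic closure of the set of such zeros thus contains $X$, and so the set is Zariski dense.
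\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:WG}]
The form $x_1^d+\cdots+x_n^d$ is transverse. We apply Theorem~\ref{thm:main} with $h=0$, $W=0$ and $e=\lceil(\deg s)/d\rceil$. It suffices to show that $\fS(s)\geq1/2$.

The gradient of the form is non-zero modulo $\mathfrak p_v$ at every point of $(\OO_v^\times)^n$. So $\sigma_v(s)$ can be computed modulo $\mathfrak p_v$. For a non-trivial additive character $\chi$ of the residue field, the bound for Gauss sums gives $|\sum_{x\neq0}\chi(x^d)|\leq d\sqrt{q_v}$. If $q\geq4d^2$, then since $n\geq5$ we get
\[
|\sigma_v(s)-1|\leq q_v\big(2d/\sqrt{q_v}\big)^n\leq(2d)^5q_v^{-3/2}.
\]
The sum of the right-hand side over all $v$ is $O_d(q^{-1/2})$. Hence $\fS(s)\geq1/2$ once $q$ is large in terms of $d$.
\end{proof}

\end{document}
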